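# The Round Complexity of Distributed Stochastic Convex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each of $m$ machines holds $n$ i.i.d. convex losses, and the machines communicate in $R$ rounds. For $G$-Lipschitz losses on a ball of radius $B$ in high dimension, we show that the minimax excess risk is
$$\Theta\Big(\frac{GB}{\sqrt{mn}}+\frac{GB}{R\sqrt n}\Big).$$
Thus $\Theta(\sqrt m)$ rounds are necessary and sufficient to match a centralized learner, however large $n$ is. We also prove matching bounds for smooth and strongly convex problems. The upper bounds use gradient-shifted local losses and send one vector per machine per round. The lower bounds allow arbitrary local computation and exponentially long messages. They answer a question of Arjevani and Shamir (2015) and, for general convex losses, a question of Dagan and Feldman (2020).

## 1. Problem and results

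### 1.1 Model

Let $\mathcal F(G,L)$ be the class of convex $G$-Lipschitz functions on $\mathbb R^d$ with $L$-Lipschitz gradient. The value $L=\infty$ means that smoothness is not required. Each of $m$ machines receives $n$ independent losses from an unknown distribution $\mathcal D$ on $\mathcal F(G,L)$. Let $F=\mathbb E_{f\sim\mathcal D}f$, assumed finite. We consider two problems.

- **(C)** Minimize $F$ over $\{\|w\|\le B\}$.
- **(S)** Minimize $F_\lambda=F+\frac\lambda2\|\cdot\|^2$ over $\mathbb R^d$. Here we write $\kappa=L/\lambda$.

The *excess risk* is the objective value at the output minus the optimal value. The centralized minimax rates are of order $GB/\sqrt{mn}$ and $G^2/(\lambda mn)$, respectively.

A protocol has $R\ge1$ rounds. In each round, all machines simultaneously broadcast messages from a countable set. A message may depend arbitrarily on the sender's data, earlier messages, private coins, and public coins $\omega$. The output is a function of $\omega$ and the transcript $\tau$. An output computed by one machine can be broadcast in an extra round.

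Some restriction is needed, since otherwise the machines could exchange all their data $Z$. We say that a protocol has *leakage* $\Lambda\ge1$ if $I(Z;\tau\mid\omega)\le\Lambda$ nats for every $\mathcal D$. For $b$-bit messages one may take $\Lambda=mRb$. Our lower bounds assume only
$$d\ge C_0\,(nR)^5\log(2m\Lambda),\tag{D}$$
where $C_0$ is an absolute constant. For messages of polynomial length, dimension $O((nR)^5\log(2mnR))$ suffices. The letters $c,C$ denote positive absolute constants.

### 1.2 Previous work

Shamir and Srebro [1] studied how much communication is needed to attain the centralized rate.

**Restricted algorithms.** Arjevani and Shamir [2] proved round lower bounds for worst-case local functions under a span-type assumption on the algorithm. Their assumption-free bound covers one round. They ask for "assumption-free lower bounds for algorithms with multiple rounds of communication," and they note that their bounds do not apply to randomly partitioned data.

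Lee, Lin, Ma and Yang [3] proved an $\tilde\Omega(\sqrt{\kappa/n}\log(1/\epsilon))$ bound for a restricted class of first-order methods. Later results, including work from 2026, restrict oracle access [4, 5, 6] or assume a span condition [7].

**Unrestricted algorithms.** Dagan and Feldman [8] proved strong one-round lower bounds under communication constraints, local differential privacy, and statistical queries. They left open whether a small number of rounds suffices for convex optimization or linear classification. Round separations in local privacy are known for pointer chasing itself [9]. Lower bounds on the total number of bits, such as [10], do not constrain the number of rounds once messages of that size are allowed.

**Upper bounds.** The accelerated method of [3] uses $\tilde O((1+\sqrt{\kappa/n})\log(1/\epsilon))$ rounds; see also [11]. Combined with standard smoothing and regularization, it gives the upper bounds below up to logarithmic factors.

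### 1.3 New results

We prove multi-round lower bounds for arbitrary protocols on i.i.d. data. We also remove the logarithmic losses from the upper bounds, so that the two sides match up to constants.

**Theorem 1 (convex losses).** For problem (C), with $L\in(0,\infty]$, put
$$\mathcal R=\frac{GB}{\sqrt{mn}}+\min\Big\{\frac{GB}{R\sqrt n},\ \frac{LB^2}{R^2n}\Big\}.$$

(a) Every protocol satisfying (D) has expected excess risk at least $c\mathcal R$ for some $\mathcal D$.

(b) Suppose that $L=\infty$ or $R\ge5\lceil\log_2\log_2(4m)\rceil$. In every dimension, some $R$-round protocol with $O(d\log(2dmn))$-bit messages has expected excess risk at most $C\mathcal R$ for all $\mathcal D$.

**Theorem 2 (strongly convex objectives).** For problem (S), with $1200\le\kappa\le\infty$, put
$$R^*=\begin{cases}1+\dfrac{\log m}{\log(2n/\kappa)},&\kappa\le n,\\[2mm] \sqrt{\kappa/n}\,\log(2mn/\kappa),&n<\kappa\le mn,\\[1mm] \sqrt m,&\kappa>mn.\end{cases}$$

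(a) Suppose a protocol satisfying (D) has expected excess risk at most $AG^2/(\lambda mn)$ for all $\mathcal D$. Then $R\ge c_AR^*$, where $c_A>0$ depends only on $A$.

(b) In every dimension, $O(R^*)$ rounds of $O(d\log(2dmn))$-bit messages suffice for expected excess risk $O(G^2/(\lambda mn))$.

The case $n=1$ of our construction addresses the questions of [2] and [8].

**Corollary 3.** Let $\epsilon_R=c\min\{GB/R,\ LB^2/R^2\}$.

(i) Let an even number of machines hold arbitrary functions in $\mathcal F(G,L)$, and let $F$ be their average. Suppose an $R$-round protocol sends at most $\Lambda$ bits in total, and $d\ge CR^5\log(2\Lambda)$. Then on some instance, with probability at least $2/3$, its error is at least

- $\epsilon_R$ for (C);
- $cG^2/(\lambda R^2)$ for (S) with $L=\infty$;
- $c\lambda\|w^*\|^2e^{-CR/\sqrt\kappa}$ for (S) with $\kappa\ge1200$, where $w^*\ne0$ is the minimizer.

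(ii) Consider an $R$-round, fully interactive, $\varepsilon$-locally private protocol with $m$ users, each holding one sample. If $d\ge CR^5\log(2m(1+\varepsilon))$, it cannot solve (C) for all $\mathcal D$ with error below $\epsilon_R$ and success probability $2/3$.

(iii) The same is true of algorithms making $N$ statistical queries of tolerance $\theta\le1$ in $R$ rounds, if $d\ge CR^5\log(2N/\theta)$.

Part (i) gives all four rates of [2] for unrelated functions, with no structural assumption on the algorithm.

**Scope.** The hard losses are general convex functions with exponentially long descriptions. We do not settle the linear classification part of the question in [8]. We have not optimized the exponent in (D).

### 1.4 Methods and credit

The upper bounds use the mechanism behind Chen and Sun's distributed discriminant analysis [12], which goes back to [13, 14, 15]. One machine minimizes its local loss, shifted by a linear term so that its gradient at the current point is the global gradient. This yields a one-step error recursion.

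In [12] the recursion follows from concentration of the local covariance. We derive it from algorithmic stability [16], which needs no uniform concentration. We then accelerate it in the spirit of [17, 18].

The lower bound combines tree pointer chasing [19] with secret sharing [20], so that no $n$ samples determine a pointer. The machines' inputs overlap, which obstructs the usual round elimination. We therefore delete random subtrees from each sample and use the fact that a transcript is informative about only a few independent bits, as in [21]. The convex embedding uses nearly orthogonal vectors, as in [22], and the smooth interpolation inequality of [23].

## 2. Pointer chasing with overlapping inputs

Fix $p\in(0,1/2]$. Put $K=2n$, $k=R+1$, and $\eta=1/(24mR)$. Let $Q$ be the least power of two with
$$Q\ge\eta^{-4}p^{-2n}\Lambda.$$
Identify $[K]$ with $K$ distinct elements of $\mathbb F_Q$. Let $\mathcal P$ be the set of polynomials over $\mathbb F_Q$ of degree at most $n$. We use two facts.

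- **(P1)** Distinct members of $\mathcal P$ agree on at most half of $[K]$.
- **(P2)** Given its values at $n$ or fewer points, a uniform member of $\mathcal P$ is uniform on a set of size at least $Q$.

A *node* of depth $t\le k$ is a sequence in $\mathcal P^t$, and a *leaf* is a node of depth $k$. Give each non-leaf node $v$ an independent uniform pointer $X_v\in\mathcal P$. The *true path* is defined by $v_0=\emptyset$ and $v_t=(v_{t-1},X_{v_{t-1}})$. It ends at the leaf $h^*=v_k$.

A *sample of type* $j\in[K]$ is generated as follows. Independently *cut* each node of depth $1,\dots,R$ with probability $p$. The sample is the pair $(j,H)$, where
$$H=\big\{h\in\mathcal P^k:\ h_t(j)=X_{(h_1,\dots,h_{t-1})}(j)\text{ for all }t,\text{ and no prefix of }h\text{ is cut}\big\}.$$
The sample depends on $X$ only through the values $X_v(j)$. If $v$ is cut, the sample does not depend on $X_v$ at all. Also, $h^*\in H$ with probability at least $1-Rp$.

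Give each machine $n$ samples, with independent cuts. Let $J$ denote all the types, and let $\xi=(\xi_1,\dots,\xi_m)$ denote the cuts of the $m$ machines. The types may have any joint law independent of $(X,\xi,\omega)$. Write $Y=(X,J,\omega)$.

**Lemma 4.** If an $R$-round protocol satisfies $I(\xi;\tau\mid Y)\le\Lambda$, then every function of $(\omega,\tau)$ equals $h^*$ with probability at most $1/4$.

*Proof.* Let $X^i$ consist of the values $X_v(j)$ for all nodes $v$ and all types $j$ held by machine $i$. Let $\tau_{i,t}$ be the message of machine $i$ in round $t$.

Given $(Y,\xi)$, the probability of a transcript prefix is a product over machines. The $i$th factor is the probability that machine $i$ sends its recorded messages when shown the recorded messages of the others. This has two consequences.

- **(F1)** Given $(Y,\tau_{\le t})$, the $\xi_i$ are independent. The conditional law of $\xi_i$ depends only on $(J,\omega,X^i,\tau_{<t},\tau_{i,t})$.
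- **(F2)** Given $(Y,\tau_{<t})$, the law of $\tau_{i,t}$ depends only on $(J,\omega,X^i,\tau_{<t})$.

Let $E_{i,v}$ be the event that all $n$ samples of machine $i$ cut $v$. It has probability $p^n$. Let $P_Y$ be the law of the transcript given $Y$. Let $P_Y^v$ be its law given $Y$ and $\bigcap_iE_{i,v}$. The law $P_Y^v$ does not depend on $X_v$. By Bayes' rule and (F1),
$$\frac{P_Y^v(\tau_{\le t})}{P_Y(\tau_{\le t})}=\prod_{i=1}^m\frac{\Pr[E_{i,v}\mid Y,\tau_{\le t}]}{p^n}.\tag{1}$$

Define the *ideal law* of $(Y,\tau_{\le t})$ by drawing $Y$ as usual and then drawing $\tau_{\le t}$ from $P_Y^{v_t}$. Let $\delta_t$ be its total variation distance from the true law. At $t=0$ the transcript is empty, so $\delta_0=0$. We show that
$$\delta_t\le\delta_{t-1}+3m\eta\qquad(1\le t\le R).\tag{2}$$

Fix $t$. Let $\mathcal B_i$ be the set of depth-$t$ nodes $v$ with
$$\Pr[E_{i,v}\mid Y,\tau_{\le t}]<(1-\eta)p^n.$$

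*Step 1: $\mathcal B_i$ is usually small.* The events $E_{i,v}$ are independent given $Y$. Pinsker's inequality and superadditivity of information for independent variables give
$$2\eta^2p^{2n}\,\mathbb E|\mathcal B_i|\le\sum_vI(\mathbf 1_{E_{i,v}};\tau_{\le t}\mid Y)\le\Lambda.$$
By Markov's inequality and the choice of $Q$, we have $\Pr[|\mathcal B_i|>\eta Q]\le\eta$.

*Step 2: a small $\mathcal B_i$ usually misses $v_t$.* Define a hybrid law by drawing $(Y,\tau_{<t})$ from the ideal law at time $t-1$, and then drawing round $t$ from its true conditional law. This is well defined because $P_Y^v\ll P_Y$. The hybrid is at distance $\delta_{t-1}$ from the true law.

Under the hybrid, condition on $J$, $\omega$, the event $v_{t-1}=v$, all pointers other than $X_v$, and $X^i$. By (P2), $X_v$ is now uniform on at least $Q$ values. The law of $\tau_{<t}$ does not depend on which value it takes. By (F2), neither does the conditional law of $\tau_{i,t}$.

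Hence $X_v$ remains uniform after we also condition on $(\tau_{<t},\tau_{i,t})$. By (F1), this conditioning determines $\mathcal B_i$. Since $v_t=(v,X_v)$, the event
$$\{v_t\in\mathcal B_i,\ |\mathcal B_i|\le\eta Q\}$$
has hybrid probability at most $\eta$.

*Step 3.* Take a union bound over $i$ under the hybrid, pass to the true law, and apply Step 1. This gives
$$\Pr\Big[v_t\in\bigcup_i\mathcal B_i\Big]\le\delta_{t-1}+2m\eta.$$
Outside this event, the ratio (1) at $v=v_t$ is at least $1-m\eta$. Since $\delta_t$ is the true expectation of $(1-\text{ratio})_+$, inequality (2) follows.

Therefore $\delta_R\le1/8$. Under the ideal law at time $R$, the last pointer $X_{v_R}$ is uniform given $(v_R,\omega,\tau)$. So the true probability of guessing $h^*$ is at most $1/8+1/Q\le1/4$. ∎

## 3. Embedding the tree in convex losses

**Proposition 5.** Let $\lambda,B>0$ and $1/n\le\nu\le R$. Put
$$G_0=15(1+\nu)\sqrt n\,\lambda B,\qquad L_0=600\,n\nu(1+\nu)\lambda.$$
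For every protocol satisfying (D), there is a distribution on $\mathcal F(G_0,L_0)$ for which, with probability at least $3/4$, the excess risk is at least
$$\frac{\lambda B^2}{36}\Big(1+\frac1\nu\Big)^{-R}.\tag{3}$$
This holds for both (C) and (S).

### 3.1 Construction

Set $q=\nu/(1+\nu)$, $\beta=9(1+\nu)$, and $\gamma=1/(1+2\beta)$. Define positive amplitudes by
$$a_t^2=B^2(1-q)q^{t-1}\quad(t\le R),\qquad a_k^2=B^2q^R.$$
Then $\sum_ta_t^2=B^2$, and $\sum_{t>s}a_t^2\le\nu a_s^2$ for every $s$. Use the tree of Section 2 with
$$p=\frac{\lambda a_k}{24RG_0}.$$

For each non-leaf node $v$ and each $y\in\mathbb F_Q$, choose a unit vector $e(v,y)\in\mathbb R^{d_0}$. We require that distinct vectors have inner product at most $\gamma$ in absolute value. There are at most $Q^{(n+1)k}$ vectors. By Hoeffding's inequality and a union bound, normalized random sign vectors work with $d_0=O(\gamma^{-2}nk\log Q)$.

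Take $kK$ mutually orthogonal copies of $\mathbb R^{d_0}$, indexed by $(t,j)\in[k]\times[K]$. Since $q\ge1/(2n)$ and $\nu\le R$, we have $\gamma^{-1}=O(R)$ and $\log(1/p)=O(R\log 2n)$. The total dimension is therefore
$$O\big(n^2R^4\,(nR\log 2n+\log(2m\Lambda))\big).$$
By (D), the construction fits in $\mathbb R^d$.

For a leaf $h$, let $u_{t,j}(h)$ be the vector $e((h_1,\dots,h_{t-1}),h_t(j))$ placed in copy $(t,j)$. Define
$$U_t(h)=\frac1{\sqrt K}\sum_{j=1}^Ku_{t,j}(h),\qquad w_h=\sum_{t=1}^ka_tU_t(h),$$
$$g_{h,j}=\lambda\sum_{t=1}^ka_t\Big[\beta U_t(h)-(1+\beta)\sqrt K\,u_{t,j}(h)\Big].$$
Each bracket has squared norm $\beta^2-2\beta(1+\beta)+(1+\beta)^2K\le(1+\beta)^2K$. Hence all the $g_{h,j}$ have the same norm, and
$$\|g_{h,j}\|\le G_0,\qquad\|w_h\|=B,\qquad\frac1K\sum_jg_{h,j}=-\lambda w_h.\tag{4}$$

**Lemma 6.** Let the leaves $h\ne h'$ first differ at position $s$. Then $\|w_h-w_{h'}\|>2a_k/3$. If also $h_s(j)=h'_s(j)$, then
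$$\langle g_{h,j}-g_{h',j},\,w_h\rangle\ge\frac{\|g_{h,j}-g_{h',j}\|^2}{2L_0}.\tag{5}$$

*Proof.* Write $r_{t,l}=\langle u_{t,l}(h),u_{t,l}(h')\rangle$ and
$$r_t=\langle U_t(h),U_t(h')\rangle=\frac1K\sum_lr_{t,l}.$$
For $t<s$ these numbers equal $1$. For $t>s$ they lie in $[-\gamma,\gamma]$, because the prefixes differ. By (P1), $r_s\le(1+\gamma)/2$.

In particular $r_k\le(1+\gamma)/2$. Thus $\|w_h-w_{h'}\|^2\ge2a_k^2(1-r_k)\ge(1-\gamma)a_k^2$, which proves the first claim.

For the second claim, direct expansion gives
$$\langle g_{h,j}-g_{h',j},w_h\rangle=\lambda\sum_ta_t^2\big[\beta(1-r_t)-(1+\beta)(1-r_{t,j})\big].$$
We bound the bracket in three cases.

- For $t<s$, it is zero.
- For $t=s$, we have $r_{s,j}=1$, so it is at least $\beta(1-\gamma)/2\ge\beta/3$.
- For $t>s$, it is at least $-1-\gamma(1+2\beta)=-2$.

The left side of (5) is therefore at least $\lambda a_s^2(\beta/3-2\nu)\ge\lambda a_s^2(1+\nu)$.

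In the difference $g_{h,j}-g_{h',j}$, the terms involving $u_{s,j}$ alone cancel. Using $1+\beta\le10(1+\nu)$ and $n\nu\ge1$, we obtain
$$\|g_{h,j}-g_{h',j}\|^2\le\lambda^2a_s^2\big[4\beta^2+4\nu(1+\beta)^2K\big]\le1200\,\lambda^2a_s^2\,n\nu(1+\nu)^2.$$
Dividing by $2L_0$ gives (5). ∎

### 3.2 Proof of Proposition 5

For a sample $(j,H)$, let $\mathcal K=\operatorname{conv}\{g_{h,j}:h\in H\}$, with $\mathcal K=\{0\}$ if $H$ is empty. Define its loss by
$$f(w)=\max_{g\in\mathcal K}\Big\{\langle g,w\rangle-\frac{\|g\|^2}{2L_0}\Big\}.$$
This function is convex, and its gradient is the projection of $L_0w$ onto $\mathcal K$. Thus $f\in\mathcal F(G_0,L_0)$. For fixed $X$, let $\mathcal D_X$ be the law of $f$ under a uniform type and random cuts.

Put $w^\circ=w_{h^*}$. We claim that
$$h^*\in H\quad\Longrightarrow\quad\nabla f(w^\circ)=g_{h^*,j}.\tag{6}$$
Let $h'\in H\setminus\{h^*\}$ first differ from $h^*$ at position $s$. By the definition of $H$, we have $h'_s(j)=h^*_s(j)$. Write $g=g_{h^*,j}$ and $g'=g_{h',j}$. Since $\|g\|=\|g'\|$, we have $\|g-g'\|^2=2\langle g-g',g\rangle$. So (5) says
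$$\langle L_0w^\circ-g,\ g'-g\rangle\le0.$$
This holds for every generator $g'$ of $\mathcal K$, so $g$ is the projection of $L_0w^\circ$. That proves (6).

By (4) and (6),
$$\|\nabla F(w^\circ)+\lambda w^\circ\|\le2RpG_0=\lambda a_k/12.$$
For any $w$, write $r=\|w-w^\circ\|$. Convexity gives
$$F(w)-F(w^\circ)\ge\lambda\langle w^\circ,w^\circ-w\rangle-\frac{\lambda a_kr}{12}=\frac\lambda2\big(B^2-\|w\|^2\big)+\frac{\lambda r^2}2-\frac{\lambda a_kr}{12}.$$
In (C), the first term on the right is nonnegative. In (S), it cancels against the regularizer. In both problems, $r\ge a_k/3$ therefore forces excess risk at least $\lambda a_k^2/36$, which equals (3).

Now draw $X$ at random and run the protocol on $\mathcal D_X$. Given $(X,\omega)$, the transcript depends on $(J,\xi)$ only through the data $Z$. Hence
$$I(\xi;\tau\mid X,J,\omega)\le I(J,\xi;\tau\mid X,\omega)\le I(Z;\tau\mid X,\omega)\le\Lambda.$$
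If the output is within distance $a_k/3$ of $w^\circ$, then by Lemma 6 the nearest $w_h$ identifies $h^*$. By Lemma 4, this has probability at most $1/4$. Averaging gives a fixed $X$ with the same bound. ∎

## 4. Proofs of the lower bounds

**Theorem 1(a).** Apply Proposition 5 with $\nu=R$ and
$$\lambda=\min\Big\{\frac{G}{30R\sqrt n\,B},\ \frac{L}{1200\,nR^2}\Big\}.$$
Then $G_0\le G$, $L_0\le L$, and $(1+1/R)^{-R}\ge1/e$. This gives the second term of $\mathcal R$.

The first term is the classical bound for $mn$ pooled samples. It follows from the two-point argument with linear losses $\pm Gw_1$ whose sign has mean $\pm c/\sqrt{mn}$. The larger of the two bounds is at least $c\mathcal R$. ∎

**Theorem 2(a).** Let $x=\kappa/(1200n)$, $\nu_*=\min\{x,\sqrt x\}$, and $\nu=\min\{\nu_*,R\}$. Then $1/n\le\nu\le R$ and $L_0\le L$. Choose $B$ so that $G_0=G$. Comparing (3) with the assumed risk gives
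$$m\le CA\,(1+\nu)^2(1+1/\nu)^R.\tag{7}$$

If $R\le\nu_*$, then (7) gives $R\ge c_A\sqrt m$. This suffices, since $R^*=O(\sqrt m)$ in all cases.

If $R>\nu_*$, then $(1+1/\nu_*)^R\ge2$ by Bernoulli's inequality. Together with (7), this yields
$$R\ge c_A\,\frac{\log\big(2+m/(1+\nu_*)^2\big)}{\log(1+1/\nu_*)}.$$
We have $\nu_*\asymp\kappa/n$ when $\kappa\le n$, and $\nu_*\asymp\sqrt{\kappa/n}$ when $\kappa>n$. Substituting these and using $R\ge1$ proves all three cases. ∎

**Corollary 3.** For (i), two parties can each simulate half of the machines, so it suffices to treat two machines. Take $n=1$ and give them one sample each, of types $1$ and $2$. Lemma 4 applies because the transcript has entropy $O(\Lambda)$.

With probability at least $1-2Rp\ge0.99$, both samples contain $h^*$. In that case, (4) and (6) show that the average loss has gradient exactly $-\lambda w^\circ$ at $w^\circ$. So $w^\circ$ is a minimizer, and the argument of Section 3.2 gives (3) with overall probability at least $2/3$. Fix the two functions by averaging.

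For the first bound, use the parameters from Theorem 1(a). For the second and third, take $\nu=R$ and $\nu=\min\{R,\sqrt{\kappa/1200}\}$ respectively, and choose $B$ so that $G_0=G$.

For (ii), changing one user's input changes the law of $(\omega,\tau)$ by a factor of at most $e^\varepsilon$. Hence the leakage is at most $\max\{1,m\varepsilon\}$. Apply Proposition 5 as in Theorem 1(a).

For (iii), answer each query by averaging $O(\theta^{-2}\log 2N)$ unbiased one-bit reports from fresh users. This preserves the number of rounds, and all answers are within tolerance with probability at least $0.99$. Apply Proposition 5 to the resulting protocol. ∎

## 5. Proofs of the upper bounds

Let $\mathcal W=\{\|w\|\le B\}$. For problem (S), set $B=G/\lambda$, so that $\mathcal W$ contains the minimizer. In either problem, $w^*$ denotes a minimizer.

Write $D_f(y,x)=f(y)-f(x)-\langle\nabla f(x),y-x\rangle$. We use two standard facts.

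- If $f$ is convex and $L$-smooth on $\mathbb R^d$, then
$$\|\nabla f(y)-\nabla f(x)\|^2\le2L\min\{D_f(y,x),D_f(x,y)\}.\tag{8}$$
- If $f\in\mathcal F(G,\infty)$, its Moreau envelope $\min_y\{f(y)+\frac{L'}2\|y-\cdot\|^2\}$ belongs to $\mathcal F(G,L')$ and lies between $f-G^2/(2L')$ and $f$.

### 5.1 The shifted local loss

A *step* at a point $x$ takes two rounds and uses only machines that have not been used before.

In the first round, a group of $m'$ machines broadcast their average gradients at $x$. They round each coordinate randomly and without bias to a grid of mesh $G/\sqrt{dn}$, which takes $O(d\log(2dn))$ bits. The average $\hat g$ of these messages is unbiased for $\nabla F(x)$. Its mean squared error is at most $5G^2/(4m'n)$. Let $\sigma^2$ be any upper bound on this quantity.

In the second round, one further machine, with losses $f_1,\dots,f_n$, uses the surrogate
$$S(w)=F(x)+\langle\hat g,w-x\rangle+\hat D(w,x),\qquad\hat D=\frac1n\sum_{i=1}^nD_{f_i},$$
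to compute and broadcast a new point. Up to an irrelevant constant, $S$ is the shifted local loss of [12–15].

For fixed $w$ we have $\mathbb ES(w)=F(w)$. With $e=\hat g-\nabla F(x)$, we also have
$$F(w)-S(w)=D_F(w,x)-\hat D(w,x)-\langle e,w-x\rangle.\tag{9}$$
We first treat broadcast points as exact. Section 5.4 handles their rounding.

**Lemma 7 (stability).** Let $\psi_1,\dots,\psi_n$ be i.i.d. convex $L_1$-smooth functions, uniformly bounded on $\mathcal W$ together with their gradients. Let $\Psi$ be their expectation and $\hat\Psi$ their average. Let $\phi$ be a fixed continuous $\mu$-strongly convex function, and let $\hat y$ minimize $\hat\Psi+\phi$ on $\mathcal W$. If $L_1\le\mu n/4$, then
$$\mathbb E[\Psi(\hat y)-\hat\Psi(\hat y)]\le\frac{5V}{2\mu n},\qquad\text{where }V=\mathbb E\|\nabla\psi_1(\hat y)\|^2.$$

*Proof.* Replace $\psi_1$ by an independent copy $\psi_1'$, and let $\hat y'$ be the new minimizer. The common part of the two objectives is $\mu$-strongly convex. Their optimality conditions therefore give
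$$\mu n\,\|\hat y-\hat y'\|\le\|\nabla\psi_1(\hat y)-\nabla\psi_1'(\hat y')\|.$$
Thus $\mathbb E\|\hat y-\hat y'\|^2\le4V/(\mu n)^2$.

By exchangeability, the quantity to be bounded equals $\mathbb E[\psi_1(\hat y')-\psi_1(\hat y)]$. Smoothness and Cauchy–Schwarz bound it by $2V/(\mu n)+2L_1V/(\mu n)^2$. ∎

**Lemma 8 (one step).** Suppose the losses are convex and $L$-smooth. Fix $x,z,u\in\mathcal W$, $\alpha\in(0,1)$, and $\mu\ge\frac{5\alpha^2L}{(1-\alpha)n}$. Define
$$z^+=\arg\min_{y\in\mathcal W}\Big\{S\big((1-\alpha)x+\alpha y\big)+\frac\mu2\|y-z\|^2\Big\},\qquad x^+=(1-\alpha)x+\alpha z^+.$$
Then
$$\mathbb E\Big[F(x^+)-F(u)+\frac\mu2\|z^+-u\|^2\Big]\le(1-\alpha)\big(F(x)-F(u)\big)+\frac\mu2\|z-u\|^2+\frac{\alpha^2\sigma^2}{2\mu}.\tag{10}$$

*Proof.* The Bregman divergence of $S$ is $\hat D$. Expand $S(x)$ and $S(u)$ around $x^+$, combine them with weights $1-\alpha$ and $\alpha$, and drop $\hat D(u,x^+)\ge0$. This gives
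$$S(x^+)+(1-\alpha)\hat D(x,x^+)\le(1-\alpha)F(x)+\alpha S(u)+\alpha\langle\nabla S(x^+),z^+-u\rangle.$$
By the optimality of $z^+$, the last term is at most
$$\frac\mu2\big(\|z-u\|^2-\|z^+-u\|^2-\|z^+-z\|^2\big).$$

It remains to replace $S(x^+)$ by $F(x^+)$, using (9). Condition on $\hat g$ and apply Lemma 7 to
$$\psi_i(y)=D_{f_i}\big((1-\alpha)x+\alpha y,\ x\big),\qquad L_1=\alpha^2L.$$
By (8) and symmetry, $V\le2\alpha^2L\,\mathbb E\hat D(x,x^+)$. Therefore
$$\mathbb E\big[D_F(x^+,x)-\hat D(x^+,x)\big]\le(1-\alpha)\,\mathbb E\hat D(x,x^+).$$
Finally, since $\mathbb Ee=0$,
$$-\mathbb E\langle e,x^+-x\rangle=-\alpha\,\mathbb E\langle e,z^+-z\rangle\le\frac{\alpha^2\sigma^2}{2\mu}+\frac\mu2\mathbb E\|z^+-z\|^2.$$
Adding these inequalities gives (10). ∎

**Lemma 9 (acceleration).** Suppose the losses are convex and $L$-smooth. Fix $u\in\mathcal W$ and $\Delta,\rho>0$. Let the starting points satisfy $\mathbb EF(x_0)-F(u)\le\Delta$ and $\mathbb E\|z_0-u\|^2\le\rho^2$. Then $T$ steps, using $M\ge2T$ fresh machines in total, give
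$$\mathbb EF(x_T)-F(u)\le\frac{6\Delta}{T^2}+\frac{15L\rho^2}{nT^2}+\frac{4G\rho}{\sqrt{Mn}}.$$

*Proof.* Each step has $\lfloor M/T\rfloor-1\ge M/(3T)$ gradient machines. So we may take $\sigma^2=4G^2T/(Mn)$. In step $t=1,\dots,T$, use
$$\alpha_t=\frac2{t+3},\qquad\mu_t=\frac{\Gamma}{(t+2)(t+3)},\qquad\Gamma=\frac{30L}n+\frac{2\sigma T^{3/2}}\rho.$$
The condition of Lemma 8 holds because $4(t+2)/(t+1)\le6$. Multiply (10) by $(t+2)(t+3)$ and sum over $t$. The sum telescopes, giving
$$\mathbb EF(x_T)-F(u)\le\frac{6\Delta+\Gamma\rho^2/2}{T^2}+\frac{2T\sigma^2}\Gamma.$$
Substituting $\Gamma$ and $\sigma$ finishes the proof. ∎

Lemmas 8 and 9 also apply to the losses $f+\frac\lambda2\|\cdot\|^2$, with $L+\lambda$ in place of $L$. The regularizer is known to all machines, so it adds no gradient noise.

### 5.2 Proof of Theorem 1(b)

In round 1, machine 1 broadcasts the averaged projected subgradient solution $x_0$ for its own samples. Its expected excess risk is at most $GB/\sqrt n$.

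Let $T=\lfloor\min\{R,\sqrt m\}/5\rfloor$ and $M=\lfloor m/3\rfloor$. If $T=0$, then $x_0$ already meets the claimed bound. So assume $T\ge1$.

**The Lipschitz rate.** Replace each loss by its Moreau envelope with $L'=GT\sqrt n/B$. This changes the objective by at most $GB/(2T\sqrt n)$. Lemma 9, with $z_0=0$, $u=w^*$ and $\rho=B$, gives excess risk
$$O\Big(\frac{GB}{T\sqrt n}+\frac{GB}{\sqrt{mn}}\Big).$$
This is $O(\mathcal R)$ if $L\ge L'$ or $R>\sqrt m$.

**The smooth rate.** In the remaining case, $L<L'$ and $T=\lfloor R/5\rfloor\ge\log_2\log_2(4m)$. Use the original losses. We first take $T$ warm-up steps on $M$ machines, again with $\sigma^2=4G^2T/(Mn)$. Put
$$\mathcal E=5LB^2/n+\sigma B.$$

Suppose the current expected excess risk is at most $4\theta^2\mathcal E$, where $\theta\ge1$. Apply Lemma 8 with
$$z=0,\qquad u=w^*,\qquad1-\alpha=\frac1{2\theta},\qquad\mu=\frac{10\theta L}n+\frac\sigma B.$$
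The new expected excess risk is at most
$$2\theta\mathcal E+5\theta LB^2/n+\sigma B\le3\theta\mathcal E.$$
So each step replaces $\theta^2$ by $\theta$.

Since $\mathcal E\ge GB/\sqrt{mn}$, we may start with $\theta^2=m$. After $T$ steps, $\theta^2\le2$ and the risk is at most $8\mathcal E$. Now apply Lemma 9 on $M$ further machines, with $z_0=0$ and $\rho=B$. The final risk is
$$O\Big(\frac{LB^2}{nT^2}+\frac{GB}{\sqrt{mn}}\Big)=O(\mathcal R).$$
We have used $1+4T\le R$ rounds and $1+2M\le m$ machines. ∎

### 5.3 Proof of Theorem 2(b)

Machine 1 first broadcasts its regularized empirical minimizer. Replacing one sample moves this point by at most $2G/(\lambda n)$. By the exchangeability argument in Lemma 7, its expected excess risk is at most $2G^2/(\lambda n)$. We may therefore assume that $m$ exceeds a large absolute constant.

**Case $\kappa>n/64$.** Let $\Delta_i=2^{2-i}G^2/(\lambda n)$. Phase $i=0,1,\dots$ starts from a point with expected excess risk at most $\Delta_i$. Put
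$$L_i=\min\{L,\ 4G^2/\Delta_i\}=\lambda\min\{\kappa,2^in\}.$$
If $L_i<L$, replace the losses by their Moreau envelopes with parameter $L_i$. This changes the objective by at most $\Delta_i/8$.

Apply Lemma 9 to the regularized losses, with $u=w^*$ and with $x_0=z_0$ equal to the current point. Strong convexity allows $\rho^2=2\Delta_i/\lambda$. The resulting excess risk is at most
$$\Delta_i\Big(\frac18+\frac7{T^2}+\frac{30(L_i+\lambda)}{\lambda nT^2}+4\sqrt{2^i/M}\Big).$$
This is at most $\Delta_i/4<\Delta_{i+1}$ for suitable
$$T=O\big(1+\min\{\kappa/n,\,2^i\}^{1/2}\big),\qquad M=O(2^i).$$
The machines suffice to continue until $2^i\asymp m$, when the risk is $O(G^2/(\lambda mn))$. Summing $T$ over the phases gives $O(R^*)$ rounds.

**Case $\kappa\le n/64$.** Here the plain shifted-loss iteration is optimal. Let $x^+$ minimize $S_\lambda=S+\frac\lambda2\|\cdot\|^2$ on $\mathcal W$. Optimality gives
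$$S_\lambda(x^+)+\hat D(w^*,x^+)+\frac\lambda2\|x^+-w^*\|^2\le S_\lambda(w^*).$$

Apply Lemma 7 with $\psi_i=D_{f_i}(\cdot,x)$ and $\mu=\lambda$. Splitting the gradient difference at $w^*$ and using (8), we get
$$V\le4L\big[\mathbb E\hat D(w^*,x^+)+D_F(x,w^*)\big].$$
Since $\nabla F_\lambda(w^*)=0$, we have $D_F(x,w^*)\le F_\lambda(x)-F_\lambda(w^*)$. Also,
$$-\mathbb E\langle e,x^+-x\rangle=-\mathbb E\langle e,x^+-w^*\rangle\le\frac{\sigma^2}{2\lambda}+\frac\lambda2\mathbb E\|x^+-w^*\|^2.$$
Put $\vartheta=10\kappa/n<1/6$. Combining these bounds with (9) yields
$$\mathbb EF_\lambda(x^+)-F_\lambda(w^*)\le\vartheta\,\big(F_\lambda(x)-F_\lambda(w^*)\big)+\frac{\sigma^2}{2\lambda}.\tag{11}$$

Run $T=\lceil\log m/\log(1/\vartheta)\rceil=O(R^*)$ steps, with $\lceil2^{t-T}m/8\rceil$ gradient machines in step $t$. This uses at most $m/4+2T+1\le m$ machines. By (11), the final risk is at most
$$\vartheta^T\frac{2G^2}{\lambda n}+\frac{CG^2}{\lambda mn}\sum_{t=1}^T(2\vartheta)^{T-t}=O\Big(\frac{G^2}{\lambda mn}\Big).\qquad∎$$

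### 5.4 Finite precision

Round each broadcast point to a $\zeta B$-net of $\mathcal W$, where $\zeta=(2mn)^{-C}$. This takes $O(d\log(2mn))$ bits. In Lemma 8, compute $x^+$ from the rounded $z^+$.

All objectives above are $2G$-Lipschitz on $\mathcal W$, and every $\mu$ used is at most $(2mn)^{O(1)}G/B$. For large enough $C$, rounding therefore adds at most $GB(2mn)^{-10}$ to the initial error and to each use of (10) or (11).

There are at most $m$ steps. In Lemma 9 and in the iteration of (11), these errors enter with weights at most one. In the warm-up and the restart phases, they are absorbed by the slack in the displayed bounds. Every target accuracy is at least $GB/(mn)$, so all the stated rates hold with finite messages.

## References

1. O. Shamir, N. Srebro. Distributed stochastic optimization and learning. Allerton 2014.
2. Y. Arjevani, O. Shamir. Communication complexity of distributed convex learning and optimization. NIPS 2015. arXiv:1506.01900.
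3. J. D. Lee, Q. Lin, T. Ma, T. Yang. Distributed stochastic variance reduced gradient methods and a lower bound for communication complexity. arXiv:1507.07595.
4. B. Woodworth, J. Wang, A. Smith, B. McMahan, N. Srebro. Graph oracle models, lower bounds, and gaps for parallel stochastic optimization. NeurIPS 2018.
5. B. Woodworth, B. Bullins, O. Shamir, N. Srebro. The min-max complexity of distributed stochastic convex optimization with intermittent communication. COLT 2021.
6. The minimax complexity of federated optimization under interpolation: the role of oracle models. arXiv:2610.38354, 2026.
7. N. Kluger, A. Attia, T. Koren. Near-optimal decentralized stochastic convex optimization over networks. arXiv:2606.04757, 2026.
8. Y. Dagan, V. Feldman. Interaction is necessary for distributed learning with privacy or communication constraints. STOC 2020. arXiv:1911.04014.
9. M. Joseph, J. Mao, A. Roth. Exponential separations in local differential privacy. SODA 2020.
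10. M. Braverman, A. Garg, T. Ma, H. Nguyen, D. Woodruff. Communication lower bounds for statistical estimation problems via a distributed data processing inequality. STOC 2016.
11. J. Wang, W. Wang, N. Srebro. Memory and communication efficient distributed stochastic optimization with minibatch prox. COLT 2017.
12. H. Chen, Q. Sun. Distributed sparse multicategory discriminant analysis. AISTATS 2022. arXiv:2202.10913.
13. O. Shamir, N. Srebro, T. Zhang. Communication-efficient distributed optimization using an approximate Newton-type method. ICML 2014.
14. J. Wang, M. Kolar, N. Srebro, T. Zhang. Efficient distributed learning with sparsity. ICML 2017.
15. M. I. Jordan, J. D. Lee, Y. Yang. Communication-efficient distributed statistical inference. JASA, 2019.
16. O. Bousquet, A. Elisseeff. Stability and generalization. JMLR, 2002.
17. Z. Allen-Zhu. Katyusha: the first direct acceleration of stochastic gradient methods. STOC 2017.
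18. C. Song, Y. Jiang, Y. Ma. Variance reduction via accelerated dual averaging for finite-sum optimization. NeurIPS 2020.
19. E. Viola, A. Wigderson. One-way multiparty communication lower bound for pointer jumping with applications. Combinatorica, 2009.
20. A. Shamir. How to share a secret. Communications of the ACM, 1979.
21. O. Shamir. Fundamental limits of online and distributed algorithms for statistical learning and estimation. NIPS 2014.
22. V. Feldman. Generalization of ERM in stochastic convex optimization: the dimension strikes back. NIPS 2016.
23. A. Taylor, J. Hendrickx, F. Glineur. Smooth strongly convex interpolation and exact worst-case performance of first-order methods. Mathematical Programming, 2017.
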